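# Configurations of special Weierstrass points

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** (*The main result*) Let $P$ be a point on a smooth complex curve of genus $g$, with gaps $n_1<\dots<n_g$. Its *type* is the partition $\lambda=(n_g-g,\dots,n_1-1)$, and its *weight* is $|\lambda|$. A Weierstrass point is *simple* if it has weight 1, and *special* otherwise.

A *configuration* is a list $\Lambda=(\lambda^1,\dots,\lambda^r)$ of partitions of size at least 2. Put
$$|\Lambda|:=\sum|\lambda^i|,\qquad e(\Lambda):=\sum(|\lambda^i|-1).$$
The locus in $M_{g,r}$ where each $P_i$ has type $\lambda^i$ has codimension at most $|\Lambda|$ at every point. Where equality holds it is called *dimensionally proper*. This can only happen if $e(\Lambda)\le 3g-3$. Theorem 6.1 shows that, for bounded weights, this is asymptotically the only restriction:

> *Fix $m\ge2$ and $\varepsilon>0$, and let $g$ be large. Let $\Lambda$ be any configuration with all $|\lambda^i|\le m$ and $e(\Lambda)\le(3-\varepsilon)g$. Then there is a smooth curve of genus $g$ having exactly $r$ special Weierstrass points, of types $\lambda^1,\dots,\lambda^r$, at which the locus above is dimensionally proper.*

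In particular, for large $g$, every integer between $g^3-g-(3-\varepsilon)g$ and $g^3-g$ is the number of Weierstrass points of some curve of genus $g$.

**1.2.** (*Motivation*) The Weierstrass points stratify the moduli space, and the first question is which strata exist. For one point, Eisenbud and Harris [EH3] and Komeda [Ko] realized every primitive gap sequence of weight at most $g-1$ in the expected codimension. Pflueger [Pf2] extended this to effective weight at most $g-1$. For all the Weierstrass points of a curve at once there is Vermeulen's classification [Ve] in genus 3. We know of no earlier general existence theorem for configurations in large genus.

The two divisorial strata, of types $(1,1)$ and $(2)$, were studied by Diaz [Di] and Cukierman [Cu]. Cumino, Esteves and Gatto [CEG, Thm. 3.4] found the limits of their special points on a union $X\cup_AY$ of general curves. If the node is general on $Y$, the limits on $X$ are the special ramification points of $|K_X+(g_Y+1)A|$ other than $A$. Our starting point is to keep the genus of $X$ fixed and let $g_Y$ grow. This puts us in the setting of higher-order Weierstrass points.

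**1.3.** (*Higher order*) By the theorem of Mumford and Neeman [Ne], the ramification points of $|kK_X|$ equidistribute on $X$ as $k\to\infty$. Theorem 3.2 is its counterpart for special points in families. In genus $h$, with $n=h^0(kK_X)$, it reads
$$n^{-2|\Lambda|}\,[\text{dimensionally proper locus of }\Lambda]\ \longrightarrow\ \bigwedge_{i=1}^r\frac{\beta_i^{|\lambda^i|}}{H(\lambda^i)}.$$
Here the $\beta_i$ are Betti forms and $H(\lambda)$ is the product of the hook lengths of $\lambda$.

We deduce existence with no $\varepsilon$. For $h\ge3$ and large $k$, every configuration with all $|\lambda^i|\le h$ and $e(\Lambda)\le3h-3$ occurs in any given open subset of $M_{h,r}$ (Theorem 4.3). If $e(\Lambda)\le3h-4$, all the other ramification points can be made simple (Theorem 5.2).

For ordinary Weierstrass points we do not reach the exact bound $3g-3$. Nor do we obtain an explicit lower bound for $g$ in terms of $m$ and $\varepsilon$.

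**1.4.** (*Earlier ideas*) Equidistribution toward a Betti form is known for torsion values of sections; see for instance [DM]. Rescaling a section of large height to a linear map appears in [XY], and in [GaG] for intersections with a divisor over a curve. In Section 4 we use the separation of holomorphic and antiholomorphic variables of [ACZ]; compare also [Ga2]. In Section 5 we use Gao's Ax–Schanuel theorem, made uniform by an o-minimality argument in the spirit of [KZ].

**1.5.** (*Layout*) Section 2 fixes notation and states the results we quote. Section 3 proves equidistribution, Section 4 shows that the limit is nonzero, and Section 5 rules out unwanted special points. Section 6 passes to ordinary Weierstrass points.

## 2. Preliminaries

**2.1.** (*Types*) Let $V$ be an $n$-dimensional space of sections of a line bundle on a smooth curve $X$ of genus $h$. Let $a_0<\dots<a_{n-1}$ be its orders of vanishing at $P$. The *type* of $P$ for $V$ is the partition with parts $a_{n-i}-(n-i)$.

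For a partition $\lambda$ set
$$W^\lambda(X,P):=\{N\in\operatorname{Pic}^{h-1}X:\ h^0(N+(i-\lambda_i)P)\ge i\text{ whenever }\lambda_i>0\}.$$
Let $L$ have degree $n+h-1$, with $n$ large. Then the type of $P$ for $H^0(L)$ contains $\lambda$ if and only if $L-nP\in W^\lambda(X,P)$.

A point is special exactly when its type contains $(2)$ or $(1,1)$. The locus $W^{(2)}(X,P)$ is $W_{h-2}+P$, and $W^{(1,1)}(X,P)$ is its Serre dual. For $h\ge2$, both have codimension 2 for every $(X,P)$.

**2.2.** (*General pointed curves*) Let $h\geq 2$. There is a dense Zariski open set $\mathcal U\subset M_{h,1}$ over which the following hold for all $\lambda$.

1. The locus $W^\lambda(X,P)$ has pure codimension $|\lambda|$, and is empty if $|\lambda|>h$ [EH2, Thm. 4.5].
2. With its determinantal structure it has class $\theta^{|\lambda|}/H(\lambda)$ [Pf1, §1.1].
3. This structure is generically reduced, by the pointed Gieseker–Petri theorem [COP].

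By generic smoothness we may also assume that the universal locus $W^\lambda$ is smooth over $\mathcal U$ away from a closed subset that is nowhere dense in each fiber.

**2.3.** (*Families*) A *family* consists of:

- a smooth connected variety $S$;
- a smooth projective curve $\mathcal X\to S$ of genus $h\ge2$, with $(X_s,P)\in\mathcal U$ for some $s$ and $P$;
- sections $M$ of $\operatorname{Pic}^{h-1}(\mathcal X/S)$ and $D$ of $\operatorname{Pic}^1(\mathcal X/S)$.

Put $L_n:=M+nD$. Let $T$ be the variety of tuples $(s,P_1,\dots,P_r)$ with the $P_i\in X_s$ distinct. Let $T^\circ$ be the dense Zariski open subset where every $(X_s,P_i)$ lies in $\mathcal U$. The $\sigma_i:=D-P_i$ are sections of the Jacobian over $T$, and
$$L_n-nP_i=M+n\sigma_i.\tag{1}$$

Let $R_n(\Lambda)\subset T$ be the locus where the type of each $P_i$ for $H^0(L_n)$ contains $\lambda^i$. A point of it is *proper* if the types are exactly the $\lambda^i$ and the local codimension is $|\Lambda|$.

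We call a family *full* if $h\ge3$, the variety $S$ is étale over the moduli space of curves with level-3 structure, and one of the following holds.

- **(P)** $(2h-2)D=K$ and $M=(h-1)D$. Then $L_n=kK$ for $n=(2k-1)(h-1)$.
- **(L)** $D=A$ and $M=K-(h-1)A$, where $A$ is a section of $\mathcal X$ that meets no Weierstrass point. Then $L_n=K+(n-h+1)A$.

Both kinds exist. For (P), pass to a finite étale cover of the moduli space. For (L), take an open subset of a general multisection of the universal curve.

**2.4.** (*Betti coordinates*) Write a family of complex tori locally as $\mathcal J_t=\mathbb C^e/\Omega_t\mathbb Z^{2e}$, with $\Omega_t$ a holomorphic $e\times2e$ matrix. A holomorphic section $\sigma$ has a holomorphic lift $\tilde\sigma(t)=\Omega_tb(t)$. The real analytic map $b$, with values in $\mathbb R^{2e}$, gives its *Betti coordinates*. The map
$$\ell_t:=\Omega_t\,db=d\tilde\sigma-(d\Omega)\,b(t)$$
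from the tangent space at $t$ to $\operatorname{Lie}\mathcal J_t$ is complex linear and independent of the choices made.

Write $\ell_i$ for the map attached to $\sigma_i$. Let $\theta$ also denote the translation-invariant form of the principal polarization. The *Betti form* of $\sigma_i$ is $\beta_i:=\ell_i^*\theta$. It is semipositive, with kernel $\ker\ell_i$.

**2.5.** (*Definable sets*) "Definable" refers to the o-minimal structure $\mathbb R_{\rm an}$. We use two facts from [vdDM]. The members of a definable family have a bounded number of connected components. Also, a definable set is a finite union of connected real analytic submanifolds.

**2.6.** (*Ax–Schanuel*) Let $\mathbb H$ be the Siegel space of genus $h$. Let $\mathfrak A^N$ be the $N$th fiber power of the universal abelian variety over $A_h$, with level-3 structure. Let $\Gamma$ be an irreducible analytic germ in the graph of the uniformization $\mathbb H\times\mathbb C^{Nh}\to\mathfrak A^N$. Let $\mathcal H$ be the smallest weakly special subvariety of $\mathfrak A^N$ containing its image. Gao's theorem [Ga1] states that
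$$\dim\Gamma^{\rm Zar}\ \ge\ \dim\Gamma+\dim\mathcal H.\tag{2}$$

Suppose the image of $\Gamma$ in $A_h$ has positive dimension and contains a Hodge generic point. Then $\mathcal H$ maps onto $A_h$, because $\mathrm{Sp}_{2h}$ is almost simple. By the description of weakly special subvarieties in [Ga3], $\mathcal H$ is then a component of a subgroup scheme defined by linear relations with integer coefficients.

**2.7.** (*Limit linear series*) We use [EH2, Thms. 3.3 and 3.4] in the following form. Let $B$ be the base of a versal deformation of a stable pointed curve $(C_0,P_1,\dots,P_r)$ of compact type and genus $g$. After an étale base change, there is a $B$-scheme $G$ parameterizing the refined limit $\mathfrak g^{g-1}_{2g-2}$'s whose type at each $P_i$ contains $\lambda^i$. Every component of $G$ has dimension at least $\dim B-|\Lambda|$.

Along an arc in $G$ with smooth general curve, the series at the special point is the limit of the canonical series. In particular, the weight of a smooth point of the special curve is the total weight of the Weierstrass points converging to it.

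## 3. The limit distribution

**Proposition 3.1.** *Let $\mathcal J\to T$ be a family of complex tori of dimension $e$ over a ball $T\subset\mathbb C^d$. Let $\sigma$ be a holomorphic section, with Betti coordinates $b$. Let $Z'\subset Z\subset\mathcal J$ be closed analytic subsets, and let $w\le d$. Assume:*

1. *For each nonzero $\nu\in\mathbb Z^{2e}$, the function $\nu\cdot b$ is nonconstant.*
2. *For almost every $t$, the fiber $Z_t$ has pure codimension $w$. Moreover, it has a nowhere dense analytic subset $N_t\supset Z'_t$ such that, at each point of $Z_t- N_t$, the set $Z$ is a manifold submersive over $T$.*

*Let $\zeta_t$ be the translation-invariant form with the class of $Z_t$. Let $G_n$ be the set of $t$ with $n\sigma(t)\in Z-Z'$ near which $(n\sigma)^{-1}(Z)$ is a submanifold of codimension $w$. Then $n^{-2w}[G_n]\to\ell^*\zeta$ as currents.*

*Proof.* Put $q:=d-w$. Let $\phi$ be a test form of bidegree $(q,q)$, and $Q\subset T$ a closed ball whose interior contains its support. Let $\mathbb B\subset\mathbb C^d$ be the unit ball. Choose a continuous $\rho\ge0$ of integral 1, compactly supported in $\mathbb B$.

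*Rescaling.* For $p=(t,y,\epsilon)\in Q\times\mathbb R^{2e}/\mathbb Z^{2e}\times[0,\epsilon_0]$, with $\epsilon_0$ small, define $\Phi_p\colon2\mathbb B\to\mathcal J$ as follows. The point $\Phi_p(v)$ lies over $t+\epsilon v$ and has Betti coordinates
$$y+\frac{b(t+\epsilon v)-b(t)}{\epsilon}.$$
This is real analytic in $(p,v)$, including at $\epsilon=0$, where $\Phi_p(v)=\Omega_ty+\ell_t(v)$. It is holomorphic in $v$, since for $\epsilon>0$ it lifts to
$$\Omega_{t+\epsilon v}\big(y-b(t)/\epsilon\big)+\tilde\sigma(t+\epsilon v)/\epsilon.$$
For $p_n(t):=(t,nb(t),1/n)$ we have $\Phi_{p_n(t)}(v)=n\sigma(t+v/n)$.

Define $G(p)\subset\mathbb B$ like $G_n$, with $\Phi_p$ in place of $n\sigma$. Let $\phi_p$ be the form in $v$ whose coefficients are those of $\phi$ evaluated at $t+\epsilon v$. Put
$$I(p):=\int_{G(p)}\rho\,\phi_p.$$

*A uniform bound.* By 2.5, the intersections of the sets $\Phi_p^{-1}(Z)\cap\overline{\mathbb B}$ with real affine subspaces have a bounded number of components. Almost every subspace of real codimension $2q$ is transversal to $G(p)$, and so meets it in a bounded number of points. By Crofton's formula there is a constant $c$ such that, for every $p$ and every ball $B_\delta$ of radius $\delta$,
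$$\operatorname{vol}_{2q}\big(G(p)\cap B_\delta\big)\le c\,\delta^{2q}.\tag{3}$$
Hence $I$ is bounded. By Fubini's theorem, for large $n$,
$$\int_{G_n}\phi=n^{2d}\int_Q\Big(\int_{s\in G_n}\rho\big(n(s-t)\big)\,\phi\Big)dt=n^{2w}\int_QI\big(p_n(t)\big)\,dt.\tag{4}$$

*Continuity.* We claim that $I$ is continuous at $p_0=(t,y,0)$ for almost all $(t,y)$. Take $t$ as in hypothesis 2. By Sard's theorem, for almost every $y$ the map $\Phi_{p_0}$ is transversal in $\mathcal J_t$ to $Z_t-N_t$ and to the strata of a stratification of $N_t$. Then $F:=\Phi_{p_0}^{-1}(N_t)\cap\overline{\mathbb B}$ has complex dimension less than $q$, and is empty if $q=0$.

So $F$ is covered by finitely many open balls with $\sum\delta_j^{2q}$ arbitrarily small. By (3), these balls contribute arbitrarily little to $I(p)$, uniformly in $p$. Away from $F$, the map $\Phi_{p_0}$ avoids $Z'$. It is also transversal to $Z$ in $\mathcal J$ there, because $Z$ is submersive over $T$. By the implicit function theorem, $G(p)$ converges smoothly to $G(p_0)$ on compact subsets of $\mathbb B-F$. The claim follows.

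*Passing to the limit.* For $\nu\ne0$, the nonconstant analytic function $\nu\cdot b$ has a critical set of measure zero. It therefore pushes Lebesgue measure forward to an absolutely continuous measure. By the Riemann–Lebesgue lemma, for every continuous $\chi$,
$$\int_Q\chi(t)\,e^{2\pi i n\,\nu\cdot b(t)}\,dt\longrightarrow0.$$
Thus the image of $dt$ under $p_n$ converges weakly to the measure $dt\,dy$ on $\{\epsilon=0\}$. The function $I$ is bounded, and continuous almost everywhere for this measure. So (4) gives
$$n^{-2w}\int_{G_n}\phi\longrightarrow\int_Q\int I(t,y,0)\,dy\,dt.\tag{5}$$

Let $\mu$ be the invariant volume form of mass 1 on $\mathcal J_t$, and $\phi_t$ the constant form with the value of $\phi$ at $t$. The inner integral in (5) equals
$$\int_{(z,v)\in Z_t\times\mathbb B}(z-\ell_tv)^*\mu\wedge\rho\,\phi_t.$$
The integrand has constant coefficients in $z$. So we may replace integration over $Z_t$ by integration over $\mathcal J_t$ against $\zeta_t$. Substituting $z=a+\ell_tv$ and integrating over $a$ leaves $\int_{\mathbb B}\rho\;\ell_t^*\zeta_t\wedge\phi_t$. Hence the limit in (5) is $\int_T\ell^*\zeta\wedge\phi$. ∎

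**Theorem 3.2.** *Consider a family as in 2.3, and a configuration $\Lambda$ with all $|\lambda^i|\le h$ and $|\Lambda|\le\dim T$. Let $G_n\subset T$ be the set of smooth proper points of $R_n(\Lambda)$. Then*
$$n^{-2|\Lambda|}[G_n]\longrightarrow\bigwedge_{i=1}^r\frac{\beta_i^{|\lambda^i|}}{H(\lambda^i)}.$$

*Proof.* The statement is local on $T$. Let $\mathcal J$ be the $r$th fiber power of the Jacobian, let $\sigma=(\sigma_1,\dots,\sigma_r)$, and put
$$Z_t:=\prod_i\big(W^{\lambda^i}(X_s,P_i)-M\big).$$
Let $Z'$ be the union of the analogous loci obtained by adding a box to one $\lambda^i$. By (1), $R_n(\Lambda)=(n\sigma)^{-1}(Z)$.

By 2.2, hypothesis 2 of Proposition 3.1 holds on $T^\circ$, and $\zeta_t$ is the product of the forms $\theta^{|\lambda^i|}/H(\lambda^i)$ on the factors. For hypothesis 1, suppose the $i$th block of $\nu$ is nonzero, and move $P_i$ alone. Then $\nu\cdot b$ is, up to a constant, the real part of the integral of a nonzero holomorphic differential. So it is nonconstant. ∎

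**Remark 3.3.** Let $X$ be a general curve. Take $S=X$, with the constant family, the diagonal section $A$, and $L_g=K+(g-h+1)A$. This is the test family of [CEG, 6.2]. Theorem 3.2 says that the pairs $(A,P)$ with $P$ a proper point of type $(2)$, or of type $(1,1)$, equidistribute on $X\times X$ toward $\beta^2/2$. The total mass of this form is $h(h-1)$. This agrees with the leading term of the exact count quoted there,
$$h(h-1)\big((g\pm1)^2(g-h+1)^2-(h\pm1)^2\big).$$

## 4. Existence in high order

**Lemma 4.1.** *Let $X$ be a nonhyperelliptic curve of genus $h\geq3$. There are $\alpha_1,\alpha_2,\alpha_3\in H^0(K)$ such that, for general $P_1,P_2,P_3$, the map*
$$\bigoplus_{i=1}^3H^0(K-P_i)\to H^0(2K),\qquad(\xi_i)\mapsto\sum\xi_i\alpha_i,$$
*is injective.*

*Proof.* Let $E$ be a general effective divisor of degree $h-2$. Then $|K-E|$ is a pencil without base points. Let $\alpha_1,\alpha_2$ be a basis of it. By the base-point-free pencil trick, $\alpha_1H^0(K)+\alpha_2H^0(K)$ has dimension $2h-h^0(E)=2h-1$. So it equals $H^0(2K-E)$.

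Choose $\alpha_3$ with no zero on $E$. Since $E$ imposes independent conditions on $H^0(K)$, the map $H^0(K)^3\to H^0(2K)$ given by the $\alpha_i$ is onto. Its kernel has dimension 3, and hence consists of the Koszul relations
$$(c_2\alpha_3-c_3\alpha_2,\ c_3\alpha_1-c_1\alpha_3,\ c_1\alpha_2-c_2\alpha_1),\qquad c\in\mathbb C^3.$$
Asking the $i$th entry to vanish at $P_i$ gives a linear system in $c$ with determinant
$$\alpha_3(P_1)\alpha_1(P_2)\alpha_2(P_3)-\alpha_2(P_1)\alpha_3(P_2)\alpha_1(P_3).$$
This is nonzero for general points, because $\alpha_2/\alpha_3$ is nonconstant. ∎

**Proposition 4.2.** *For a full family and $r=3$, the map $(\ell_1,\ell_2,\ell_3)$ has rank $3h$ on a dense open subset of $T$.*

*Proof.* By real analyticity it is enough to find one such point. Fix $s$ with $X:=X_s$ nonhyperelliptic, and work near a triple of points as in Lemma 4.1. Let $\omega=(\omega_1,\dots,\omega_h)$ be the normalized differentials and $\tau$ the period matrix. Then
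$$\ell_i=d\tilde\sigma_i-(d\tau)\,y_i,\qquad y_i=(\operatorname{Im}\tau)^{-1}\operatorname{Im}\tilde\sigma_i.\tag{6}$$

First let the $y_i$ be arbitrary vectors of $\mathbb C^h$, and let $\Psi_y$ be the resulting map to $\mathbb C^{3h}$. Whatever $y$ is, $\Psi_y$ sends $\partial/\partial P_i$ to $-\omega(P_i)$ in the $i$th factor. The quotient of $\mathbb C^{3h}$ by these three vectors is dual to $\bigoplus H^0(K-P_i)$.

The transpose of $d\tau$ is, up to a constant, the multiplication of differentials, with values in $H^0(2K)=T_s^*S$. Choose $y_i$ with $y_i\cdot\omega=\alpha_i$. By Lemma 4.1, the map $((d\tau)y_i)_i$ is onto the quotient above. Hence $\Psi_{Ry}$ is onto for large $R$. So $F(P,y):=\det\Psi_y$ is not identically zero. It is holomorphic in $P=(P_1,P_2,P_3)$ and polynomial in $y$.

Suppose now that $F$ vanishes for all $P$ when $y$ is given by (6). With $s$ fixed, $\tilde\sigma_i$ is a function $u_i(P_i)$, which extends to the universal cover $\widetilde X$. Substitute in $F$
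$$y_i=\tfrac1{2\sqrt{-1}}(\operatorname{Im}\tau)^{-1}\big(u_i(P_i)-\overline{u_i(Q_i)}\big).$$
The result is holomorphic in $P$, antiholomorphic in $Q$, and zero for $Q=P$. So it is zero for all $P$ and all $Q\in\widetilde X^3$. Deck transformations change the $u_i(Q_i)$ by arbitrary vectors of $\mathbb Z^h$, and these are Zariski dense in $\mathbb C^h$. Thus $F$ vanishes identically, a contradiction. ∎

**Theorem 4.3.** *Consider a full family, and a configuration $\Lambda$ with all $|\lambda^i|\le h$ and $e(\Lambda)\le3h-3$. Then every nonempty subset of $T$ that is open in the complex topology contains a smooth proper point of $R_n(\Lambda)$ for all large $n$.*

*Proof.* Put $w_i:=|\lambda^i|$. By Theorem 3.2, it suffices to show that $\bigwedge\beta_i^{w_i}$ is nonzero on a dense set.

Let $V_i\subset T_t^*T$ be the image of the transpose of $\ell_i$. By Proposition 4.2, on a dense open set, $\dim\sum_{i\in I}V_i=h|I|$ whenever $|I|\le3$. (If $r<3$, add auxiliary points.) Each further index $j$ raises the dimension by at least one, because only $\ell_j$ is nonzero on $\partial/\partial P_j$. So, for every $I$,
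$$\dim\sum_{i\in I}V_i\ \ge\ \min\big(h|I|,\ 3h-3+|I|\big)\ \ge\ \sum_{i\in I}w_i.$$

By Rado's theorem on independent transversals [Ra], there are $\xi_{i1},\dots,\xi_{iw_i}\in V_i$ that together are linearly independent. For some $c>0$ we have $\beta_i\ge c\sum_j\sqrt{-1}\,\xi_{ij}\wedge\bar\xi_{ij}$. Hence $\bigwedge\beta_i^{w_i}$ dominates a positive multiple of $\bigwedge_{i,j}\sqrt{-1}\,\xi_{ij}\wedge\bar\xi_{ij}$, which is nonzero. ∎

## 5. The remaining ramification points

Fix a full family. Given $t=(s,P_1,\dots,P_r)\in T$, call $P_0\in X_s$ *free* if it differs from the $P_i$ and, in case (L), from $A$. Put $\sigma_0:=D-P_0$.

**Lemma 5.1.** *Let $a=(a_0,\dots,a_r)$ be a nonzero integer vector. The set of $t\in T$ admitting a free point with $\sum_{i=0}^ra_i\sigma_i=0$ lies in a closed subvariety $\Sigma_a\subsetneq T$.*

*Proof.* The set is constructible. Suppose it is dense.

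Assume first that $a_j\ne0$ for some $j\ge1$. Fix a general $s$ and general points $P_i$ for $i\ne0,j$. We obtain a curve of pairs $(P_0,P_j)$, other than the diagonal, along which $P_j$ moves and the class of $a_0P_0+a_jP_j$ is constant. Differentiating shows that $P_0$ and $P_j$ have the same canonical image. This is impossible, as $X_s$ is not hyperelliptic.

Otherwise $a_0\sigma_0=0$ on a general curve. In case (L), the curve is a cover of $\mathbb P^1$ totally ramified at $A$ and $P_0$. Such a cover has at most $2h$ other branch points, and so at most $2h-1$ moduli. In case (P), the curve has a pluricanonical form with a single zero, and such curves also have at most $2h-1$ moduli [BCGGM, Thm. 1.1]. Since $2h-1<3h-3$, both cases are impossible. ∎

**Theorem 5.2.** *In Theorem 4.3, suppose that $e(\Lambda)\le3h-4$. Then, for all large $n$, the proper point can be chosen so that no free point is special for $H^0(L_n)$.*

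*Proof.* Put $q:=\dim T-|\Lambda|=3h-3-e(\Lambda)\ge1$. Let $Q$ be a small closed coordinate ball in the given open set and in $T^\circ$. Let $T'$ be the variety of pairs $t'=(t,P_0)$ with $t\in T^\circ$ and $P_0$ free.

Let $\sigma=(\sigma_0,\dots,\sigma_r)$, with Betti coordinates $b$. In the $(r+1)$st power of the Jacobian over $T'$, define $Z$ as in the proof of Theorem 3.2, using $W^{(2)}\cup W^{(1,1)}$ for the point $P_0$. By 2.1 and 2.2,
$$\dim Z=\dim T'+(r+1)h-|\Lambda|-2=q-1+(r+1)h.\tag{7}$$

*Real multiples.* Given $t'\in T'$, $z\in Z_{t'}$ and $c\in\mathbb R$, there is a unique germ of a section through $z$ with Betti coordinates $cb+\nu$, for a constant $\nu$. It is holomorphic, as it lifts to $c\tilde\sigma+\Omega\nu$. Let $Y(t',z,c)$ be the germ at $t'$ of the preimage of $Z$ under this section.

Let $\mathcal E$ be the set of $(t,c)\in Q\times\mathbb R$ for which some $Y(t',z,c)$, with $t'$ over $t$, has dimension at least $q$ and is finite over $S$. The set $\mathcal E$ is definable. Indeed, the curves over $Q$ form a compact set, covered by finitely many charts on which $b$ is analytic. The Betti coordinates of $z$ may be taken in the unit cube, so $cb+\nu$ stays in a fixed bounded set near $t'$. Finally, conditions on local dimension are definable.

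Let $\Sigma\subset T$ be the union of the $\Sigma_a$ and of the locus where the Jacobian is not Hodge generic. It is a countable union of closed subvarieties different from $T$.

*Claim: if $(t,c)\in\mathcal E$, then $t\in\Sigma$ or $c$ is algebraic.* Suppose not. Let $Y$ be an irreducible component of dimension at least $q$ of the corresponding germ. The map
$$(\tau,\ \tilde\sigma,\ c\tilde\sigma+\Omega\nu)\colon Y\to\mathbb H\times\mathbb C^{2(r+1)h}$$
is finite, because $\tau$ is finite on $Y$ by Torelli's theorem. Let $\Gamma$ be the graph of the uniformization over its image, so that $\dim\Gamma\ge q$. The image of $\Gamma$ in $A_h$ has positive dimension and contains a Hodge generic point.

By 2.6, $\mathcal H$ is a component of a subgroup scheme defined by $k\ge0$ independent integer relations. Write them as the rows of a matrix $(a\ \ a')$, with two blocks of size $k\times(r+1)$. Then
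$$\dim\mathcal H=\dim\mathbb H+(2r+2-k)h.$$
The block $a'$ has rank $k$. Otherwise a combination of the rows would give a nonzero relation among the $\sigma_i$ alone, contradicting $t\notin\Sigma$. As $c$ is transcendental, $a+ca'$ also has rank $k$.

On $Y$ the relations say that $(a+ca')\tilde\sigma=\Omega\nu'$ for a constant $\nu'$. So the projection of $\Gamma$ to $\mathbb H\times\mathbb C^{2(r+1)h}$ lies in an algebraic set of dimension $\dim\mathbb H+(r+1-k)h$. Its projection to $\mathfrak A^{2(r+1)}$ lies in the image of $Z$ under the algebraic map $(t',z)\mapsto(\sigma(t'),z)$. With (7), this gives
$$\dim\Gamma^{\rm Zar}\le\dim\mathbb H+(r+1-k)h+q-1+(r+1)h=\dim\mathcal H+q-1.$$
This contradicts (2) and proves the claim.

*Uniformity.* Write $\mathcal E$ as a finite union of connected analytic manifolds. By the claim, each is covered by countably many closed analytic sets. These have the form $\Sigma'\times\mathbb R$, with $\Sigma'$ one of the subvarieties making up $\Sigma$, or the form $T\times\{c\}$. By Baire's theorem and the identity theorem, each manifold lies in one such set. Hence there are a nonempty open $U\subset Q$ and an $n_0$ such that $(t,n)\notin\mathcal E$ for all $t\in U$ and $n\ge n_0$.

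For large $n$, Theorem 4.3 gives a $q$-dimensional manifold of proper points in $U$. Suppose each of its points had a free special point. Then $(n\sigma)^{-1}(Z)$ would have dimension at least $q$ at some $t'$ over a point $t\in U$. Its germ there is $Y(t',n\sigma(t'),n)$. This germ is finite over $S$, since a linear series has finitely many ramification points. So $(t,n)\in\mathcal E$, a contradiction. ∎

## 6. Ordinary Weierstrass points

**Theorem 6.1.** *For each $m\ge2$ and $\varepsilon>0$ there is a $g_0$ with the following property. Let $g\ge g_0$, and let $\Lambda$ be a configuration with all $|\lambda^i|\le m$ and $e(\Lambda)\le(3-\varepsilon)g$. Then there is $(C,P_1,\dots,P_r)\in M_{g,r}$ such that:*

1. *each $P_i$ is a Weierstrass point of type $\lambda^i$;*
2. *all other Weierstrass points of $C$ are simple;*
3. *the locus defined by condition 1 has codimension $|\Lambda|$ at $(C,P_1,\dots,P_r)$.*

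*Proof.* We may assume $\varepsilon<1$. Fix $h\ge2(m+4)/\varepsilon$ and a full family of kind (L) in genus $h$.

*The tails.* Divide $\Lambda$ greedily into configurations $\Lambda_1,\dots,\Lambda_k$ with $e(\Lambda_j)\le3h-4$. All but the last satisfy
$$e(\Lambda_j)>3h-4-m\ge(3-\varepsilon/2)h.$$
Therefore, for large $g$,
$$kh\le h+\frac{3-\varepsilon}{3-\varepsilon/2}\,g\le g-3.$$

Only finitely many configurations can occur as a $\Lambda_j$. So, for large $g$, Theorem 5.2 applies to all of them with $n=g$. For each $j\le k$ it gives a curve $X_j$ of genus $h_j:=h$, a non-Weierstrass point $A_j$, and marked points different from $A_j$. The marked points realize $\Lambda_j$ properly for
$$V_j:=H^0\big(K_{X_j}+(g-h_j+1)A_j\big),$$
and $V_j$ has no other special point on $X_j-A_j$.

The full family is a hypersurface in the deformation space of $(X_j,A_j)$. So the locus of $\Lambda_j$ has codimension at least $|\Lambda_j|$ when $A_j$ is allowed to move as well.

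Add $g-kh$ elliptic curves $(X_j,A_j)$, with $h_j:=1$ and no further marked points, and define $V_j$ by the same formula. On these, the ramification points of $V_j$ are the $g$-torsion points, all simple. Let $s\ge3$ be the total number of curves. Attach each $X_j$ at $A_j$ to a line $R$, at distinct finite points $u_j$. This gives a stable pointed curve $C_0$ of genus $g$ and compact type.

*The limit series.* View $V_j$ inside $H^0(K_{X_j}+2(g-h_j)A_j)$. Its orders at $A_j$ fill the intervals
$$[\,g-h_j-1,\ 2g-2h_j-2\,]\quad\text{and}\quad[\,2g-2h_j,\ 2g-h_j-1\,].\tag{8}$$
Let $V_R\subset H^0(K_R+\sum2h_ju_j)$ be spanned by the $g$ forms $du/(u-u_j)^a$ with $2\le a\le h_j+1$. Those of its elements that are regular at $u_j$ are the differentials of the functions in $H^0(\sum_{i\ne j}h_iu_i)$. So its orders at $u_j$ fill
$$[\,h_j-1,\ 2h_j-2\,]\quad\text{and}\quad[\,2h_j,\ g+h_j-1\,].\tag{9}$$
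The map $a\mapsto2g-2-a$ exchanges (8) and (9). Thus these aspects form a refined limit $\mathfrak g^{g-1}_{2g-2}$. It defines a point $x$ of the scheme $G\to B$ of 2.7.

*The dimension count.* Let $B_0\subset B$ be the locus, of codimension $s$, where all the nodes persist. Let $G_0$ be its preimage in $G$. On $G_0$ the orders at the nodes are semicontinuous and complementary. Hence they equal (8) and (9) near $x$.

On a tail, the orders (8) determine the aspect. Indeed, its line bundle twisted by $-2(g-h_j)A_j$ has degree $2h_j-2$ and $h_j$ sections, so it is canonical. The lowest order in (8) then forces the space of sections to be $H^0(K+(g-h_j+1)A_j)$.

On the line, (9) has weight $h_j(g-1)$. These weights add up to $g(g-1)$, the dimension of the Grassmannian of all $\mathfrak g^{g-1}_{2g-2}$'s on $R$. Ramification conditions at distinct points of $\mathbb P^1$ always have the expected codimension [EH1, Thm. 2.3]. So there are only finitely many such aspects.

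By the choice of the tails, it follows that $\dim_xG_0\le\dim B_0-|\Lambda|$.

Now $G_0$ is cut out in $G$ by the $s$ smoothing parameters of the nodes, and every component of $G$ has dimension at least $\dim B-|\Lambda|$. So each component through $x$ has exactly this dimension, and no smoothing parameter vanishes identically on it. Choose an arc in $G$ through $x$ whose general curve is smooth. On a smooth curve the only $\mathfrak g^{g-1}_{2g-2}$ is the canonical series. Thus, at a point $(C,P_1,\dots,P_r)$ of the arc near $x$, the Weierstrass type of each $P_i$ contains $\lambda^i$, and this condition has codimension $|\Lambda|$.

*All the Weierstrass points.* By Plücker's formula, the complete system $V_j$ has total weight $h_jg^2$, of which $h_j$ lies at $A_j$. The weights on the sets $X_j-A_j$ therefore add up to $g^3-g$. By 2.7, they account for the limits of all the Weierstrass points along the arc.

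The total weight converging to the $i$th marked point is $|\lambda^i|$. So $P_i$ has type exactly $\lambda^i$, and no other Weierstrass point approaches it. Every remaining limit has weight 1, so every remaining Weierstrass point of $C$ is simple. ∎
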